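\documentclass[11pt]{article}
\usepackage{amsmath, amssymb, amsthm}
\usepackage[colorlinks=true,citecolor=black,linkcolor=black,urlcolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{THM}{Theorem}[section]
\newtheorem{PROP}[THM]{Proposition}
\newtheorem{LEMMA}[THM]{Lemma}

\title{Nonrepetitive colorings of paths, trees and complete graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A sequence is nonrepetitive if no two adjacent blocks in it are identical. Thue proved that three symbols suffice to write an infinite nonrepetitive sequence. A well-known problem asks whether this remains true when every term has to be taken from its own list of three symbols. We answer this question affirmatively, and show that the terms can even be chosen online.

We also study the Thue index of a graph, the least number of colors in an edge coloring which is nonrepetitive along every path. For trees of maximum degree $\Delta$ we lower the upper bound from $3\Delta-2$ to $2\Delta+5$. For the complete graph $K_n$ we show that the Thue index equals $2^m-1$ whenever $\frac45\cdot 2^m+5\le n\le 2^m$. In particular, it is not asymptotic to $n$.
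\end{abstract}

\section{Introduction}

A sequence $r_1r_2\dots r_{2p}$ is a \emph{repetition} if $r_i=r_{i+p}$ for all $i\le p$, and a sequence is \emph{nonrepetitive} if no block of consecutive terms in it is a repetition. In 1906 Thue~\cite{thue} constructed an infinite nonrepetitive sequence on three symbols. Two symbols are not enough, since every binary sequence of length four contains a repetition. Many variants of this theorem have been studied since, and the surveys of Grytczuk~\cite{gr} and Wood~\cite{wood} give a detailed account.

Thue's construction repeatedly substitutes blocks for symbols, so it needs the same three symbols to be available everywhere. Suppose instead that the $i$-th term must come from a prescribed list $L_i$. The least list size which always allows a nonrepetitive choice is called the \emph{Thue choice number} of the infinite path. Grytczuk, Przyby\l o and Zhu~\cite{gpz} proved that it is at most four, using a version of the Local Lemma. Simpler proofs were given by Grytczuk, Kozik and Micek~\cite{gkm} and by Rosenfeld~\cite{ros1}. Whether lists of size three suffice has been asked repeatedly, see for instance \cite{gkm, gpz, ros2}. Zhao and Zhu~\cite{zz} showed that such lists allow one to avoid powers of exponent $2+\varepsilon$. Rosenfeld~\cite{ros2} gave a computer-assisted proof for the case where all lists are subsets of one four-element set. Our first result settles the question.

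\begin{THM}\label{thm:lists}
Let $L_1,L_2,\dots$ be sets of size three. Then there is a nonrepetitive sequence $w_1w_2\dots$ with $w_i\in L_i$ for all $i$. Moreover, $w_i$ can be chosen knowing only $L_1,\dots,L_i$.
\end{THM}

The proof gives an explicit rule which excludes at most two symbols at each step. It rests on an idea from the proof of the Runs Theorem by Bannai, I, Inenaga, Nakashima, Takeda and Tsuruta~\cite{runs}, who located repetitions by means of Lyndon words in two opposite orders of the alphabet. They used this to count repetitions, and we use it to prevent them. We do not know of an earlier proof of Theorem~\ref{thm:lists}, though the argument is short enough that it may have been found independently.

Alon, Grytczuk, Ha\l uszczak and Riordan~\cite{aghr} carried Thue's problem over to graphs. An edge coloring of a graph $G$ is \emph{nonrepetitive} if the colors along every path in $G$ form a nonrepetitive sequence. The least number of colors in such a coloring is the \emph{Thue index} $\pi'(G)$. Its value is not known even for trees and complete graphs. For a tree $T$ of maximum degree $\Delta\ge2$, it was shown in~\cite{aghr} that $\pi'(T)\le 4\Delta-4$. K\"undgen and Talbot~\cite{kt} improved this to $3\Delta-2$, and showed that about $1.618\Delta$ colors may be necessary. By excluding a few symbols at each step, as in Theorem~\ref{thm:lists}, we obtain the following bound.

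\begin{PROP}\label{prop:trees}
Every tree $T$ of maximum degree $\Delta$ satisfies $\pi'(T)\le 2\Delta+5$.
\end{PROP}

For complete graphs there is an algebraic coloring, also from~\cite{aghr}. Let $m=\lceil\log_2 n\rceil$, identify the vertices of $K_n$ with distinct elements of $\mathbb{F}_2^m$, and give the edge $uv$ the color $u+v$. The colors in a repetition add up to zero, so a walk carrying one is closed. Hence
$$n-1\le \pi'(K_n)\le 2^m-1 .$$
The two bounds agree when $n$ is a power of two. One might expect to save colors when $n$ is well below $2^m$. We show that almost a fifth of the vertices of $K_{2^m}$ can be deleted without saving a single color.

\begin{THM}\label{thm:complete}
Let $n\ge 2$ and $m=\lceil\log_2 n\rceil$. Then
$$\pi'(K_n)\ge \min\left\{2^m-1,\ \frac{5n}{4}-8\right\}.$$
In particular, $\pi'(K_n)=2^m-1$ whenever $n\ge \frac45\cdot 2^m+5$.
\end{THM}

It follows that $\pi'(K_n)/n$ does not converge. The closest earlier result we know is due to Bunde, Milans, West and Wu~\cite{bmww}. They proved the lower bound $2^m-1$ for all $n$, under the much stronger assumption that every walk using each color an even number of times is closed. Unlike Theorem~\ref{thm:lists}, our two results on the Thue index are partial. We determine neither the best constant for trees nor $\pi'(K_n)$ for the remaining $n$.

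In Section~\ref{sec:sparse} we prove Theorem~\ref{thm:lists} and Proposition~\ref{prop:trees}. Section~\ref{sec:complete} is devoted to complete graphs, and the last section lists some open problems. Finite sequences are also called \emph{words}, and paths never repeat a vertex.

\section{Paths and trees}\label{sec:sparse}

\subsection{Lists of size three}

Fix a linear order on the symbols, and compare words lexicographically. A word is \emph{primitive} if it is not a concatenation of two or more copies of a shorter word. The cyclic shifts of a primitive word are pairwise distinct, and the least of them is called a \emph{Lyndon word}. We need one standard property of these words.

\begin{LEMMA}\label{lemma:lyndon}
Let $X$ be a Lyndon word and $Y$ a nonempty proper suffix of $X$. Then $Y$ is strictly greater than the prefix of $X$ of the same length.
\end{LEMMA}

\begin{proof}
Write $X=ZY$. Since $YZ>X$, the word $Y$ is at least as large as that prefix. Suppose they are equal, so that $X=YZ'$ with $Z'$ of the same length as $Z$. Then $YZ>YZ'$ gives $Z>Z'$. Hence $Z'Y<ZY=X$, which is impossible because $Z'Y$ is a cyclic shift of $X$.
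\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lists}]
Let $w_0$ be an extra symbol which lies in none of the lists. Fix a linear order on all the symbols, including $w_0$. This can be done online, by placing new symbols at the end of the order as they appear. Once $w_1,\dots,w_n$ are chosen, let
$$R_n=w_nw_{n-1}\dots w_1w_0$$
be the sequence so far, read backwards. As $w_0$ occurs only at the end, none of the words $R_0,\dots,R_n$ is a prefix of another. Thus any two of them are compared at a position where they differ, and reversing the order of the symbols reverses all these comparisons. Define
$$s(n)=\max\{j<n: R_j<R_n\},\qquad g(n)=\max\{j<n: R_j>R_n\}.$$
We choose $w_{n+1}\in L_{n+1}$ so that
\begin{equation}\label{eq:rule}
w_{n+1}\ne w_{s(n)+1}\qquad\text{and}\qquad w_{n+1}\ne w_{g(n)+1},
\end{equation}
where a condition is dropped if the corresponding maximum does not exist. Both excluded symbols are already known, and $|L_{n+1}|=3$, so the choice is always possible.

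Suppose that the resulting sequence contains a repetition, and let $w_{a+1}\dots w_{a+2p}$ be a shortest one, where $a\ge 0$. Its first half is then primitive. Reversing the order of the symbols exchanges $s$ and $g$ and leaves \eqref{eq:rule} unchanged, so we may assume that $R_a<R_{a+p}$.

Let $I=\{a+p,\dots,a+2p-1\}$. For $n\in I$, the words $R_{n-p}$ and $R_n$ are obtained by writing the same $n-a-p$ symbols in front of $R_a$ and $R_{a+p}$, respectively. Therefore
\begin{equation}\label{eq:smaller}
R_{n-p}<R_n\qquad\text{for all } n\in I.
\end{equation}
The words $X_n=w_nw_{n-1}\dots w_{n-p+1}$ with $n\in I$ are the $p$ cyclic shifts of a primitive word. Fix the $n\in I$ for which $X_n$ is a Lyndon word.

If $n-p<j<n$, then $R_j$ begins with $w_j\dots w_{n-p+1}$, a nonempty proper suffix of $X_n$. Since $R_n$ begins with $X_n$, Lemma~\ref{lemma:lyndon} gives $R_j>R_n$. Together with \eqref{eq:smaller}, this shows that $s(n)=n-p$. So $w_{n+1}\ne w_{n-p+1}$ by \eqref{eq:rule}. On the other hand, $a+1\le n-p+1\le a+p$, so these are corresponding terms in the two halves of the repetition. This contradiction completes the proof.
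\end{proof}

\subsection{An upper bound for trees}

A path in a rooted tree first ascends and then descends. We will arrange that two consecutive colors reveal the direction of travel. This forces a repetition to be almost vertical, and it then remains to avoid repetitions with one term missing along the paths from the root. The idea of letting the colors advance as one moves down the tree also appears in~\cite{kt}.

Let $h=\Delta+2$, and take $\mathbb{Z}_{2h+1}$ as the set of colors. Write $x\to y$ if $y-x\in\{1,\dots,h\}$. Note that $x\to y$ and $y\to x$ never hold together, and that $x\to y\to z$ implies that $x,y,z$ are distinct.

A position $i$ of a word $w_1w_2\dots$ is a \emph{$p$-match} if $i>p$ and $w_i=w_{i-p}$. We call a word \emph{safe} if it has no $1$-match and, for every $p\ge 2$, no $p-1$ consecutive positions are $p$-matches.

Given $w_1\dots w_{n-1}$, let $t\ge 2$ be the power of two for which $n\equiv t/2 \pmod t$. Say that $p$ is \emph{critical at $n$} if $2t\le p<4t$ and each of the $t-1$ positions $n-t+1,\dots,n-1$ is a $p$-match. A color $w_n$ is \emph{admissible} after $w_1\dots w_{n-1}$ if
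\begin{description}\itemsep-1pt
\item{(A1)} $w_{n-1}\to w_n$, provided that $n\ge 2$;
\item{(A2)} $w_n\ne w_{n-3}$, provided that $n\ge 4$;
\item{(A3)} $w_n\ne w_{n-p}$ for every $p$ which is critical at $n$.
\end{description}

\begin{LEMMA}\label{lemma:safe}
Suppose that every term of a word is admissible after the terms preceding it. Then the word is safe, and at least $\Delta-1$ colors are admissible after it.
\end{LEMMA}

\begin{proof}
By (A1) and (A2) there are no $p$-matches with $p\le 3$. Let $p\ge 4$, and suppose that $a+1,\dots,a+p-1$ are all $p$-matches. Let $t\ge2$ be the power of two with $2t\le p<4t$. One of the integers $n\in\{a+t,\dots,a+2t-1\}$ satisfies $n\equiv t/2\pmod t$. The positions $n-t+1,\dots,n$ lie between $a+1$ and $a+p-1$. So $p$ is critical at $n$, and yet $w_n=w_{n-p}$, contrary to (A3). Hence the word is safe.

Now let $n-1$ be the length of the word, and let $t$ be the power of two associated with $n$. Suppose that $p<p'$ are both critical at $n$. Then $w_{i-p}=w_i=w_{i-p'}$ for $n-t+1\le i\le n-1$, so the word has $t-1\ge1$ consecutive $(p'-p)$-matches. As it is safe, $p'-p\ge t+1$. It follows that at most two values in the range $2t\le p<4t$ are critical. Thus (A2) and (A3) exclude at most three of the $h=\Delta+2$ colors allowed by (A1).
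\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:trees}]
Root $T$ at a leaf, color the edge at the root arbitrarily, and proceed downwards. Suppose that the path from the root to a vertex $v$ is colored $w_1\dots w_{n-1}$. There are at most $\Delta-1$ edges from $v$ to its children, so by Lemma~\ref{lemma:safe} we can give them distinct colors which are admissible after $w_1\dots w_{n-1}$. This yields a proper edge coloring with at most $2h+1=2\Delta+5$ colors, in which every path from the root carries a safe word.

Suppose that some path is colored by a repetition $r_1\dots r_{2p}$. Since the coloring is proper, $p\ge2$. The path ascends along its first $j$ edges and descends along the others, and by reversing it if necessary we may assume that $j\ge p$.

If $j\le 2p-2$, then $r_p\to r_{p-1}$ and $r_{2p-1}\to r_{2p}$. This is impossible, because $r_{2p-1}=r_{p-1}$ and $r_{2p}=r_p$. If $j\ge 2p-1$, then $r_{2p-1}r_{2p-2}\dots r_1$ is a block of the word on a path from the root. That word has $p-1$ consecutive $p$-matches, so it is not safe, again a contradiction.
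\end{proof}

\section{Complete graphs}\label{sec:complete}

A matrix $M$ is \emph{intercalate} if the entries in each row are distinct, the entries in each column are distinct, and
$$M(i,j)=M(i',j')\quad\text{implies}\quad M(i,j')=M(i',j).$$
Its distinct entries are called its \emph{symbols}. The addition table of $\mathbb{F}_2^m$ is the basic example.

Let us outline the proof of Theorem~\ref{thm:complete}. Given a nonrepetitive coloring with few colors, we move the two ends of an edge simultaneously along edges of the same color. First we show that the edges which can be reached in this way from a given edge form a matching. Next we show that these matchings define an intercalate matrix, and that each color class lies inside one matching. The theorem then follows from a lower bound on the number of symbols in an intercalate matrix, with which we begin.

\subsection{Intercalate matrices}

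The following lemma is not new. It is a special case of a conjecture of Yuzvinsky~\cite{yuz}, which was studied in~\cite{grz} and recently proved in full in~\cite{hs}. The case we need has a short proof, which we include. The reduction in it is the passage to a hidden matrix, a technique of Lam and Yiu (see~\cite{shapiro}).

\begin{LEMMA}\label{lemma:intercalate}
If $r,s\ge1$ and $r+s>2^m$, then every $r\times s$ intercalate matrix has at least $2^m$ symbols.
\end{LEMMA}

\begin{proof}
We use induction on $r$. Suppose first that every symbol occurs in every row, which covers the case $r=1$. Then there are $s$ symbols. Name each column by its entry in the first row, so that row $i$ becomes a permutation $\sigma_i$ of the symbols, and $\sigma_1$ is the identity. The intercalate condition says that each $\sigma_j^{-1}\sigma_i$ is its own inverse. Hence the $\sigma_i$ are their own inverses and commute, so they generate a $2$-group. The size of each orbit is a power of two. It is at least $r$, since the entries in a column are distinct. Thus $s$ is divisible by $d$, the least power of two with $d\ge r$. If $s<2^m$, then $d$ also divides $2^m$, and so $s\le 2^m-d\le 2^m-r$, contrary to the assumption.

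Otherwise some symbol $e$ occurs in exactly $t$ rows, where $1\le t<r$. After permuting rows and columns, $M(i,i)=e$ for $i\le t$. Write
$$M=\begin{pmatrix}A&B\\ C&D\end{pmatrix},\qquad M'=\begin{pmatrix}A&B&C^{T}\end{pmatrix},$$
where $A$ has size $t\times t$. The diagonal of $A$ is constant, so $A$ is symmetric. We claim that $M'$ is intercalate.

The matrices $(A\ B)$ and $(A\ C^T)$ are submatrices of $M$ and $M^T$. So we only need to consider an entry of $B$ which equals an entry of $C^T$, say $M(i,j)=M(\ell,i')$ with $i,i'\le t$ and $j,\ell>t$. Then $M(\ell,j)=M(i,i')$. Row $\ell$ does not contain $e$, so $i\ne i'$, which means that the two entries lie in different rows of $M'$. Since $A$ is symmetric, we also have $M(\ell,j)=M(i',i)$, and therefore $M(\ell,i)=M(i',j)$. This is the required equality of the two opposite entries in $M'$.

The matrix $M'$ has $t<r$ rows and $r+s-t$ columns, and all its symbols occur in $M$. We are done by induction.
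\end{proof}

\subsection{Moving an edge}

For the rest of this section, let $c$ be a nonrepetitive edge coloring of $K_n$ with $k\le \frac{5n}{4}-8$ colors. In particular, $c$ is proper. Put $c(u,u)=0$ for every vertex $u$, where $0$ is a new color, and let $S(u)=\{c(u,x):x\in V(K_n)\}$. Each set $S(u)$ contains $n$ of the $k+1$ colors, and so it misses exactly
$$\mu=k+1-n\le \frac n4-7$$
of them. For $a\in S(u)$, let $ua$ denote the vertex $x$ with $c(u,x)=a$. Since $(ua)a=u$, we have $ua\ne va$ whenever $u\ne v$ and $a\in S(u)\cap S(v)$.

An \emph{arc} is an ordered pair $p=(u,v)$ of distinct vertices, and its \emph{reverse} is $\bar p=(v,u)$. Define an auxiliary graph $\Gamma$ on the set of arcs, in which $(u,v)$ and $(x,y)$ are adjacent if $u,v,x,y$ are distinct and $c(u,x)=c(v,y)$. The neighbors of $(u,v)$ are exactly the arcs $(ua,va)$ with $a\in S(u)\cap S(v)$ and $a\notin\{0,c(u,v)\}$. Each of them is determined by either of its two vertices, and there are at most $n-2$ of them.

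We use the assumption on $c$ in the following form.
\begin{description}
\item{(R)} There is no walk $(u_0,v_0),\dots,(u_t,v_t)$ in $\Gamma$ such that $u_t=v_0$ and the vertices $u_0,\dots,u_t,v_1,\dots,v_t$ are distinct.
\end{description}
Indeed, these vertices would form a path colored by a repetition.

\begin{LEMMA}\label{lemma:common}
Let $p$ and $q$ be the ends of a path in $\Gamma$ which consists of one, two or three pairwise disjoint arcs. Then $p$ and $\bar q$ have at least $n/2$ common neighbors.
\end{LEMMA}

\begin{proof}
Write $p=(u,v)$ and $q=(u',v')$, and let $W$ be the set of at most six vertices of $K_n$ covered by the arcs of the path. Consider the vertices $y\notin W$ with $c(v,y)\in S(u)$ and $c(u',y)\in S(v')$. There are at least $n-6-2\mu$ of them. For each such $y$, the arc $p$ has a neighbor $(x,y)$ and the arc $q$ has a neighbor $(y,z)$.

The maps $y\mapsto x$ and $y\mapsto z$ are injective, with $x\notin\{u,v\}$ and $z\notin\{u',v'\}$. So after discarding at most eight further choices of $y$, we have $x,z\notin W$. For each remaining $y$, apply (R) to the walk $(x,y),p,\dots,q,(y,z)$. It follows that $z=x$. Thus $(y,x)$ is adjacent to $q$, which means that $(x,y)$ is adjacent to $\bar q$. We have found at least $n-2\mu-14\ge n/2$ common neighbors.
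\end{proof}

Write $p\sim q$ if the arcs $p$ and $q$ have a common neighbor in $\Gamma$.

\begin{LEMMA}\label{lemma:classes}
The relation $\sim$ is an equivalence relation with the following properties:
\begin{description}\itemsep-1pt
\item{(P1)} if $p\sim q$, then $q=p$, or $q=\bar p$, or $p$ and $q$ are disjoint;
\item{(P2)} every arc is equivalent to its reverse and to all its neighbors in $\Gamma$.
\end{description}
\end{LEMMA}

\begin{proof}
Let $r=(x,y)$ be a common neighbor of $p=(u,v)$ and $q=(u',v')$. If $u=u'$, then $c(v,y)=c(u,x)=c(v',y)$, and so $p=q$. The same holds if $v=v'$. If $u'=v$, then (R) applied to the walk $p,r,q$ gives $v'=u$. The case $v'=u$ is symmetric. This proves (P1).

Next we show that if $p\sim q$, then $p$ and $q$ have at least $n/2$ common neighbors. Lemma~\ref{lemma:common}, applied to a single arc, shows that $p$ and $\bar p$ always have that many. This deals with the cases $q=p$ and $q=\bar p$, and also shows that $p\sim p$ and $p\sim\bar p$. If $p$ and $q$ are disjoint, then Lemma~\ref{lemma:common} for the path $p,r,q$ provides a common neighbor $r'$ of $p$ and $\bar q$. Applying the lemma again, to $p,r',\bar q$, gives the claim.

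Since every arc has at most $n-2$ neighbors, the claim implies that $\sim$ is transitive. Finally, if $p$ and $q$ are adjacent, then Lemma~\ref{lemma:common} gives $p\sim\bar q\sim q$.
\end{proof}

We may therefore speak of the class $[u,v]=[v,u]$ of an edge $uv$. By (P1) each class is a matching in $K_n$, and by (P2)
\begin{equation}\label{eq:move}
[ua,va]=[u,v]\qquad\text{for all } a\in S(u)\cap S(v).
\end{equation}

\subsection{Moving a triangle}

The next lemma says that the classes of two sides of a triangle determine the class of the third.

\begin{LEMMA}\label{lemma:triangle}
Let $uvx$ and $u'v'x'$ be triangles with $[u,v]=[u',v']$ and $[u,x]=[u',x']$. Then $[v,x]=[v',x']$.
\end{LEMMA}

\begin{proof}
Each of the sets $S(u)\cap S(v)\cap S(x)$ and $S(u')\cap S(v')\cap S(x')$ contains at least $n-2\mu>n/2$ colors. Hence there are a color $a$ in the first set and a color $b$ in the second with $ua=u'b$. By \eqref{eq:move}, we have $[ua,va]=[u'b,v'b]$. This class is a matching, so $va=v'b$. In the same way $xa=x'b$. Using \eqref{eq:move} once more, we get
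$$[v,x]=[va,xa]=[v'b,x'b]=[v',x'].\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:complete}]
Let $c$ be as above. We have to show that $k\ge 2^m-1$.

Suppose that $uv$ and $xy$ are distinct edges in the same class. Lemma~\ref{lemma:triangle} for the triangles $uvx$ and $xyu$ gives $[v,x]=[y,u]$. Exchanging $x$ and $y$, we conclude that
\begin{equation}\label{eq:parallel}
[u,y]=[v,x]\qquad\text{and}\qquad [u,x]=[v,y].
\end{equation}

Define an $n\times n$ matrix by $M(u,u)=0$ and $M(u,v)=[u,v]$ for $u\ne v$. As the classes are matchings, no row or column contains a repeated entry. Suppose that two different cells satisfy $M(u,v)=M(x,y)$. If both lie on the diagonal, then $M(u,y)=M(x,v)$ because $M$ is symmetric. If $(x,y)=(v,u)$, then $M(u,y)=M(x,v)=0$. In the remaining case the same equality follows from \eqref{eq:parallel}. So $M$ is intercalate. Since $2n>2^m$, Lemma~\ref{lemma:intercalate} shows that there are at least $2^m-1$ classes.

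It remains to compare classes with colors. Let $ux$ and $vy$ be distinct edges of the same color. They are disjoint, so the arcs $(u,v)$ and $(x,y)$ are adjacent in $\Gamma$, and $[u,v]=[x,y]$ by (P2). Now \eqref{eq:parallel} gives $[u,x]=[v,y]$. Thus all edges of one color lie in one class, and $k\ge 2^m-1$.

Finally, if $n\ge\frac45\cdot2^m+5$, then $\frac{5n}{4}-8>2^m-2$. The lower bound then matches the coloring described in the introduction.
\end{proof}

\section{Concluding remarks}

We have shown that lists of size three always admit a nonrepetitive sequence, and we have given new bounds on the Thue index of trees and complete graphs. Each of these results leaves a natural question.

The rule \eqref{eq:rule} shows that lists of size $\ell$ admit at least $(\ell-2)^n$ nonrepetitive sequences of length $n$. For $\ell=3$ this guarantees only one sequence. It would be interesting to know whether the rule can be relaxed so as to produce exponentially many.

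For trees, the largest Thue index lies asymptotically between $1.618\Delta$ and $2\Delta$. Our coloring uses one fixed rule to tell ascending from descending pairs of colors, and such a rule needs about $2\Delta$ colors. We suspect that one can do better by letting the rule depend on the position in the tree.

Finally, is $\pi'(K_n)=2^{\lceil\log_2 n\rceil}-1$ for every $n$? The constant $5/4$ in Theorem~\ref{thm:complete} comes from the requirement $n-2\mu>n/2$, which ensures that any three vertices share more than $n/2$ colors. With close to $2n$ colors, three vertices need not share any color other than $0$, so a substitute for Lemma~\ref{lemma:triangle} would be needed. Our proof uses only repetitions on at most eight edges, and longer ones may help.

\end{document}
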